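\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\eop}{\hfill$\square$\bigskip}

\title{Heat kernel regularity beyond the Riesz transform\\ and rectifiability of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Soit $M$ une vari\'et\'e riemannienne compl\`ete de dimension $n$ v\'erifiant le doublement du volume et les in\'egalit\'es de Poincar\'e. Si le gradient du noyau de la chaleur satisfait l'estimation $L^4$ naturelle et est h\"old\'erien en moyenne quadratique, toute boule admet, hors d'une petite fraction de son volume, un plongement bilipschitzien uniforme dans $\R^n$. Si la transform\'ee de Riesz d'ordre deux est born\'ee sur $L^2$, les espaces limites sont rectifiables et de dimension constante.

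Let $M$ be a complete Riemannian $n$-manifold with volume doubling and Poincar\'e inequalities. Suppose that the gradient of the heat kernel satisfies the natural $L^4$ estimate and is H\"older continuous in quadratic mean. We prove that every ball, outside a small fraction of its volume, has a uniformly bi-Lipschitz embedding in $\R^n$. In particular the volume growth is at most Euclidean. If the second order Riesz transform is bounded on $L^2$, every ball is equivalent in the same sense to a Euclidean box, and limit spaces are rectifiable of constant dimension. No curvature bound is assumed.

\medskip
\noindent{\bf MSC numbers 2020:} 58J35, 42B20, 53C23, 28A75
\end{abstract}

\tableofcontents

\section{Introduction}

Auscher, Coulhon, Duong and Hofmann \cite{ACDH} showed that, under two-sided Gaussian bounds, the $L^p$ theory of the Riesz transform is governed by the size of the gradient of the heat kernel. That theory applies equally well to manifolds with non-negative Ricci curvature and to nilpotent Lie groups, although their geometries at infinity are very different. We show here that any H\"older gain of regularity for this gradient forces the geometry to be Euclidean, up to bounded distortion, on most of every ball. As a consequence, Bishop's volume bound, the Cheeger--Colding rectifiability theorem and the Colding--Naber constancy of dimension have versions in which the curvature assumption is replaced by the boundedness of a Riesz transform.

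\subsection{Background}

Throughout, $M$ is a complete connected Riemannian manifold of dimension $n$, without boundary. We write $d$ for the distance, $\mu$ for the Riemannian measure, $\nabla$ for both the gradient and the Levi-Civita connection, $\Delta\ge0$ for the Laplace--Beltrami operator, $p_t(x,y)$ for the heat kernel, and $V(x,r)=\mu(B(x,r))$. Fix a constant $K\ge1$. The class considered in \cite{ACDH} is defined by
$$V(x,2r)\le K\,V(x,r),\eqno(D)$$
$$\int_B|f-f_B|^2\,d\mu\le Kr^2\int_B|\nabla f|^2\,d\mu,\eqno(P)$$
for all balls $B=B(x,r)$ and all locally Lipschitz $f$, where $f_B$ is the mean of $f$ on $B$. In this class the condition
$$\||\nabla e^{-t\Delta}|\|_{p\to p}\le K/\sqrt t,\qquad t>0,\eqno(G_p)$$
is equivalent, up to the endpoint, to the $L^p$ boundedness of $\nabla\Delta^{-1/2}$ for $p>2$.

The method of \cite{ACDH} is designed to avoid any continuity of $\nabla_xp_t(x,y)$. Its authors regard bounds on the oscillation of this gradient as unrealistic for large time \cite[Section 1.5]{ACDH}, and they leave aside Riesz transforms of higher order \cite[Section 6]{ACDH}. Our purpose is to find out what such regularity implies.

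Let $0<s\le1$. We say that $(H_s)$ holds if, for all $y\in M$ and $0<\rho\le\sqrt t$, there is a smooth vector field $X$ such that
$$\|\nabla p_t(\cdot,y)-X\|_2+\rho\,\|\nabla X\|_2\le\Big(\frac{\rho}{\sqrt t}\Big)^{s}\frac{K}{\sqrt{t\,V(y,\sqrt t)}}.\eqno(H_s)$$
In $\R^n$, the infimum of the left-hand side over $X$ is comparable to the $L^2$ modulus of continuity of $\nabla p_t(\cdot,y)$ at $\rho$. So $(H_s)$ is scale invariant H\"older continuity in quadratic mean.

We say that the Riesz transform of order $1+s$ is bounded on $L^2$ if
$$\|(\nabla^*\nabla)^{s/2}\nabla f\|_2\le K\|\Delta^{(1+s)/2}f\|_2\eqno(R^{1+s})$$
for all $f\in C_c^\infty(M)$, and hence, by completeness, for all $f$ in the domain of $\Delta$. For $s=1$ this reads
$$\|\nabla^2f\|_2\le K\|\Delta f\|_2.\eqno(R^2)$$
Under $(D)$ and $(P)$, condition $(R^{1+s})$ implies $(H_s)$ with another constant. Indeed, take $X=e^{-\rho^2\nabla^*\nabla}\nabla p_t(\cdot,y)$. By the spectral theorem, the left-hand side of $(H_s)$ is at most
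$$2K\rho^s\|\Delta^{(1+s)/2}p_t(\cdot,y)\|_2\le C\rho^st^{-(1+s)/2}p_t(y,y)^{1/2},$$
and $p_t(y,y)\le C/V(y,\sqrt t)$.

\subsection{Main results}

Subsets of $M$ always carry the restriction of $d$.

\begin{theo}\label{main}
Assume $(D)$, $(P)$, $(G_4)$, and $(H_s)$ for some $s>0$. For every $\ep>0$ there is $L=L(n,K,s,\ep)$ such that every ball $B$ of $M$ contains a Borel set $E$ with $\mu(B\setminus E)\le\ep\mu(B)$ which has an $L$-bi-Lipschitz embedding in $\R^n$.
\end{theo}

The constant does not depend on the centre or the radius of $B$, and no lower bound on volumes is assumed. Here are three consequences.

\begin{cor}\label{vol}
Under the assumptions of Theorem \ref{main}:
\begin{enumerate}
\item $V(x,r)\le Cr^n$ for all $x\in M$ and $r>0$, with $C=C(n,K,s)$.
\item If $V(x,r)\simeq r^\nu$ uniformly for $x\in M$ and $r\ge1$, then $\nu$ is an integer.
\item If $M$ is quasi-isometric to a finitely generated group, this group is virtually abelian.
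\end{enumerate}
\end{cor}

At order two the assumption $(G_4)$ is not needed, and the conclusion is more precise. For $\ell=(\ell_1,\dots,\ell_n)$ with $\ell_1\ge\dots\ge\ell_n>0$, set
$$\Pi_\ell=\prod_{i=1}^n[-\ell_i,\ell_i],\qquad v_\ell(\rho)=\prod_{i=1}^n\min(\rho,\ell_i).$$
Up to constants, $v_\ell(\rho)$ is the volume of a ball of radius $\rho$ in the box $\Pi_\ell$.

\begin{theo}\label{box}
Assume $(D)$, $(P)$ and $(R^2)$. There are $C,\gamma>0$, depending only on $n$ and $K$, such that for every ball $B$ of radius $r$ one can find lengths $r\ge\ell_1\ge\dots\ge\ell_n>0$ with
\begin{equation}\label{profile}
\int_B\exp\Big(\gamma\sup_{0<\rho\le r}\Big|\log\frac{V(x,\rho)}{v_\ell(\rho)}\Big|\Big)\,d\mu(x)\le C\mu(B).
\end{equation}
Moreover, for every $\ep>0$, $B$ contains a Borel set $E$ with $\mu(B\setminus E)\le\ep\mu(B)$ which has an $L(n,K,\ep)$-bi-Lipschitz embedding in $\Pi_\ell$. The conclusions of Corollary \ref{vol} hold as well.
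\end{theo}

Note that \eqref{profile} gives $\mu(B)\simeq\ell_1\cdots\ell_n$, so the ball and the box have comparable volumes.

\medskip

There are local versions. Given $R>0$, we say that the assumptions hold {\em up to scale $R$} if $(D)$ and $(P)$ are required for $r\le R$, $(G_4)$ and $(H_s)$ for $t\le R^2$, and if $\Delta$ is replaced by $\Delta+R^{-2}$ in $(R^{1+s})$.

\begin{theo}\label{local}
If their assumptions hold up to scale $R$, then the assertions on balls in Theorems \ref{main} and \ref{box}, and the bound $V(x,r)\le Cr^n$, are true for radii at most $R$. The constants do not depend on $R$.
\end{theo}

\begin{theo}\label{limit}
Let $(M_j,o_j)$ be pointed $n$-manifolds satisfying the assumptions of Theorem \ref{main}, or those of Theorem \ref{box}, up to scale $1$ and with uniform constants. Let $({\cal X},d,\m)$ be a pointed measured Gromov--Hausdorff limit of the $M_j$, endowed with the measures $\mu_j/V(o_j,1)$. There are disjoint Borel sets ${\cal X}_0,\dots,{\cal X}_n$, covering $\m$-almost all of ${\cal X}$, such that:
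\begin{enumerate}
\item ${\cal X}_k$ is a countable union of sets that are bi-Lipschitz to subsets of $\R^k$;
\item on ${\cal X}_k$, the measure $\m$ and the Hausdorff measure ${\cal H}^k$ have the same null sets.
\end{enumerate}
Under the assumptions of Theorem \ref{box}, a single ${\cal X}_k$ has full measure.
\end{theo}

This applies in particular to the tangent cones at infinity of a manifold satisfying the global assumptions.

\subsection{Earlier results}

The related literature falls into three groups.

\begin{itemize}
\item[I.] {\em Riesz transforms.} The first order theory has recently been freed from volume assumptions: see \cite{CJLL} for $1<p<2$, and \cite{CDLY} for $p>2$ under a gradient domination. At order two, ter Elst, Robinson and Sikora \cite{ERS} characterized the Lie groups of polynomial growth on which the operators $X_iX_j\Delta^{-1}$, built from invariant vector fields, are bounded on $L^2$. The local form of $(R^2)$ is the Calder\'on--Zygmund inequality, studied under curvature assumptions in \cite{GP}.

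\item[II.] {\em Structure under curvature bounds.} For limits of manifolds with Ricci curvature bounded below, rectifiability is due to Cheeger and Colding \cite{CC}, and constancy of the dimension to Colding and Naber \cite{CN}. These theorems were extended to RCD spaces in \cite{MN,BS}, and to Kato and Dynkin bounds on the Ricci curvature in \cite{CMT1,CMT2}. Ahlfors regular RCD spaces are uniformly rectifiable \cite{HVV}. Euclidean upper bounds on the volume under integral or spectral conditions on the Ricci curvature can be found in \cite{Ca}. All these works rest on a form of Bochner's inequality. In return, \cite{CC,MN,CMT1} obtain charts with distortion close to $1$, which we do not claim.

\item[III.] {\em Singular integrals and rectifiability.} The conclusion of Theorem \ref{main} is uniform rectifiability in the sense of David and Semmes \cite{DS}, without Ahlfors regularity; see \cite{BHS} for the metric theory. For Ahlfors regular sets of codimension one in Euclidean space, it follows from the boundedness of the ambient Riesz transform \cite{NTV}. Our results are of the same type, but the operator is intrinsic.
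\end{itemize}

\subsection{About the assumptions}

The threshold $s>0$ is sharp. For $s=0$, condition $(H_s)$ follows from $(D)$ and $(P)$, with $X=0$. The three-dimensional Heisenberg group with a left-invariant Riemannian metric satisfies $(D)$, $(P)$ and every $(G_p)$ \cite{SC90}, and its volume grows like $r^4$. By Corollary \ref{vol}, it satisfies $(H_s)$ for no $s>0$. The same is true of every co-compact covering whose deck group has polynomial growth and is not virtually abelian, since $(D)$, $(P)$ and $(G_4)$ hold there \cite{Du,ACDH}. This confirms, in quadratic mean, the expectation expressed in \cite{ACDH}.

The integrated Bochner formula
$$\|\nabla^2f\|_2^2=\|\Delta f\|_2^2-\int_M{\rm Ric}(\nabla f,\nabla f)\,d\mu$$
shows that $(R^2)$ holds with $K=1$ if and only if ${\rm Ric}\ge0$; for the necessity, test on rapidly oscillating functions. So Theorems \ref{box} and \ref{limit} replace the contractivity of $\nabla^2\Delta^{-1}$ by its boundedness.

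This is a real weakening. By Kato's inequality, $(R^2)$ holds as soon as $\int{\rm Ric}_-\,\phi^2\le\theta\int|\nabla\phi|^2$ for some $\theta<1$ and all test functions $\phi$. By Hardy's inequality, this covers the smoothed cone over a round sphere of radius slightly larger than $1$, for $n\ge3$. That manifold satisfies $(D)$ and $(P)$. It also carries non-constant harmonic functions of sublinear growth, so that Yau's gradient estimate fails.

Finally, hyperbolic space satisfies $(R^2)$. Hence $(D)$ and $(P)$ cannot simply be omitted from the global statements.

\subsection{About the method}

We have no Bochner inequality, volume comparison or splitting theorem at our disposal. Three arguments replace them.

First, let $v_1,\dots,v_k$ be functions vanishing at $x$, whose gradients are almost orthonormal and close to almost parallel fields. A commutator computation shows that, along these gradients, $p_t(x,\cdot)$ varies like the Gaussian $e^{-|v|^2/4t}$. If $v$ fails to separate $x$ from a point at distance much larger than $\sqrt t$, the heat kernel has to decay in some other direction. It then provides a new coordinate.

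Second, a new coordinate can appear at most $n$ times. A stopping time argument with at most $n$ generations therefore produces the bi-Lipschitz maps.

Third, the same commutator bounds the derivative of $\log p_t(x,x)$ along a vector field $b$ in terms of $b$ and $\nabla b$, uniformly in $t$. Under $(R^2)$ there are enough Sobolev vector fields to deduce that $\log V(\cdot,\rho)$ belongs to BMO, uniformly in $\rho$. This is why the lengths $\ell_i$ are essentially the same at most points.

Several tools are borrowed. The selection of points by a maximal function follows \cite{CC}. The commutator identity is the one used by Ambrosio and Trevisan \cite{AT} for the DiPerna--Lions theory. Sobolev vector fields were used to prove constancy of the dimension in \cite{BS}, there through the regularity of their flows. Lemma \ref{krylov} is a form of Krylov's estimate \cite{Kr}, and the gluing of bi-Lipschitz maps is in the spirit of \cite{DS}.

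\section{Local estimates and a commutator}

All our statements are invariant under scaling of the metric, and assumptions up to scale $R$ hold up to any smaller scale. It is therefore enough to treat balls of radius $1$ under assumptions up to scale $1$. {\em From now on, $(D)$, $(P)$, $(H_s)$ and at least one of $(G_4)$, $(R^2)$ are assumed up to scale $1$.} This covers both theorems, since $(R^2)$ implies $(H_1)$, and it proves Theorem \ref{local} at the same time. Constants $c,C$ depend on $n,K,s$, and on other parameters only when we say so. We write
$$\|h\|_{q,B}=\Big(\frac1{\mu(B)}\int_B|h|^q\,d\mu\Big)^{1/q},\qquad {\cal M}h(x)=\sup_{0<r\le1}\|h\|_{1,B(x,r)}.$$

We use the following consequences of $(D)$ and $(P)$, see \cite[Chapter 5]{SC}. One has $V(x,\theta r)\le Ce^{C\theta}V(x,r)$ for $r\le1\le\theta$, and ${\cal M}$ is of weak type $(1,1)$. There is $\alpha\in(0,1)$ such that, for $t\le1$ and all $x,y,z\in M$,
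\begin{gather}
p_t(x,y)\ge\frac{c\,e^{-Cd^2(x,y)/t}}{V(x,\sqrt t)},\qquad p_t(x,y)+t|\partial_tp_t(x,y)|\le\frac{Ce^{-cd^2(x,y)/t}}{V(x,\sqrt t)},\label{gauss}\\
|p_t(x,y)-p_t(x,z)|\le\Big(\frac{d(y,z)}{\sqrt t}\Big)^\alpha\frac C{V(x,\sqrt t)}.\label{holder}
\end{gather}

\subsection{Interior estimates}

\begin{lem}\label{interior}
Let $f$ be smooth and let $B$ be a ball of radius $r\le1$. Then
\begin{align}
\sup_B|f|&\le C\big(\|f\|_{1,2B}+r^2\sup_{2B}|\Delta f|\big),\label{mean}\\
r\|\nabla f\|_{4,B}&\le C\big(\osc_{2B}f+r^2\sup_{2B}|\Delta f|\big).\label{l4}
\end{align}
Under $(R^2)$, the right-hand side of \eqref{l4} also bounds $r^2\|\nabla^2f\|_{2,B}$.
\end{lem}

\pf We may take $r=1$. We use finite propagation speed, as in \cite{Si}. Call an even function $\varphi$ admissible if $\hat\varphi\in C_c^\infty(-\frac12,\frac12)$. For $\tau\le1$, the kernel of $\varphi(\tau\sqrt\Delta)$ then vanishes for $d(x,y)>\tau/2$. For every $N$ we have $|\varphi(\lambda)|\le C_N\sum_{j\ge0}2^{-jN}e^{-4^{-j}\lambda^2}$. Hence the spectral theorem, Cauchy--Schwarz and \eqref{gauss} bound this kernel by $C/V(x,\tau)$, and
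$$|\varphi(\tau\sqrt\Delta)h(x)|\le C\|h\|_{1,B(x,\tau)}.$$
Fix a real admissible $\varphi$ with $\varphi(0)=1$. The functions $\lambda^2\varphi$ and $\varphi_1=-\varphi'/\lambda$ are admissible too, and
$$\psi(\lambda):=\frac{1-\varphi(\lambda)}{\lambda^2}=\int_0^1\varphi_1(\tau\lambda)\,\tau\,d\tau.$$
Set
$$\tilde f=\varphi(\sqrt\Delta)(\one_{2B}f)+\psi(\sqrt\Delta)(\one_{2B}\Delta f).$$
This function is supported in $3B$. It equals $f$ on $B$, as one sees by applying the identity $1=\varphi+\lambda^2\psi$ to a test function equal to $f$ on $2B$. This gives \eqref{mean}, and also
$$\|\tilde f\|_\infty+\|\Delta\tilde f\|_\infty\le C\sup_{2B}(|f|+|\Delta f|).$$
For the remaining estimates, first subtract a constant from $f$. Under $(G_4)$, \eqref{l4} follows from $\tilde f=e^{-\Delta}\tilde f+\int_0^1e^{-t\Delta}\Delta\tilde f\,dt$. Under $(R^2)$, the Hessian bound is immediate, and \eqref{l4} follows from the integration by parts
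$$\|\nabla\tilde f\|_4^4\le\|\tilde f\|_\infty\|\nabla\tilde f\|_4^2\big(\|\Delta\tilde f\|_2+2\|\nabla^2\tilde f\|_2\big).$$
This is legitimate since $\tilde f\in W^{2,q}$ for all finite $q$. \eop

Fix $x\in M$ and put, for $\tau\le1$,
$$f_\tau=p_\tau(x,\cdot),\qquad\Phi_\tau=f_\tau+\sqrt\tau\,|\nabla f_\tau|+\tau|\Delta f_\tau|.$$

\begin{lem}\label{average}
Let $H,W\ge0$. Suppose that $\|H\|_{2,B(x,\theta\sqrt\tau)}\le a\theta$ for all $\theta\ge1$, and that $\|W\|_{4,B'}\le a'$ for all balls $B'$ of some fixed radius not exceeding $\sqrt\tau$. Then $\int_MH\,\Phi_\tau W\,d\mu\le Caa'$.
\end{lem}

\pf Cover $M$ by balls $B_m=B(y_m,\sqrt\tau)$ with bounded overlap, and let $\theta_m=1+d(x,y_m)/\sqrt\tau$. Then $\|H\|_{2,B_m}\le Cae^{C\theta_m}$ and $\|W\|_{4,B_m}\le Ca'$. By \eqref{gauss} and \eqref{l4}, $\|\Phi_\tau\|_{4,B_m}\le Ce^{-c\theta_m^2}/V(x,\sqrt\tau)$. Apply H\"older's inequality on each $B_m$ and sum. \eop

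\subsection{The commutator of a vector field with the Laplacian}

For a smooth compactly supported vector field $Y$ and smooth functions $f,g$, write $Yf=\langle Y,\nabla f\rangle$ and
$${\cal B}_Y(f,g)=\int_M\big[(Yf)\Delta g-(Y\Delta f)g\big]\,d\mu.$$

\begin{lem}\label{comm}
$\displaystyle|{\cal B}_Y(f,g)|\le C\int_M|\nabla Y|\big(|\nabla f||\nabla g|+|g||\Delta f|\big)\,d\mu$.
\end{lem}

\pf Integration by parts gives
$${\cal B}_Y(f,g)=\int_M\big[\langle\nabla(Yf),\nabla g\rangle+\langle\nabla f,\nabla(Yg)\rangle+g\,\Delta f\dv Y\big]\,d\mu.$$
Expand the first two terms. Since Hessians are symmetric, the parts containing second derivatives add up to $Y\langle\nabla f,\nabla g\rangle$. After one more integration by parts, the integrand becomes
$$\langle\nabla_{\nabla g}Y,\nabla f\rangle+\langle\nabla_{\nabla f}Y,\nabla g\rangle+\big(g\Delta f-\langle\nabla f,\nabla g\rangle\big)\dv Y,$$
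which has the stated bound. \eop

\section{Proof of the main result}

\subsection{Frames and the gain of one coordinate}

For a smooth map $u:M\to\R^k$, let $G_u=(\langle\nabla u_i,\nabla u_j\rangle)_{ij}$, with the convention $\det G_u=1$ if $k=0$. Let $0<\delta\le1$. We call $u$ a {\em $(k,\delta)$-frame} on a ball $B$ of radius $r\le1$ if the following three conditions hold.
\begin{itemize}
\item[(F1)] $|u|\le r/\delta$ and $|\Delta u|\le1/(\delta r)$ on $4B$.
\item[(F2)] For each $\rho\in(0,r]$ there is a $k$-tuple $X^\rho$ of smooth vector fields with
$$\|\nabla u-X^\rho\|_{2,2B}+\rho\|\nabla X^\rho\|_{2,2B}\le\delta^{-1}(\rho/r)^\delta.$$
\item[(F3)] $\mu(B\cap\{\det G_u\ge\delta\})\ge\delta\mu(B)$.
\end{itemize}
Every ball carries a $(0,1)$-frame, and no ball carries a frame with $k>n$.

In the rest of this subsection, $u$ is a $(k,\delta)$-frame on a ball $B$ of radius $1$, and constants may depend on $\delta$. Let $\beta=\delta/2$, and call $\rho$ dyadic if $\rho\in\{1,\frac12,\frac14,\dots\}$. By \eqref{l4}, (F1) and (F2), the function
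$$U=|\nabla u|^2+\sum_{\rho\ {\rm dyadic}}\rho^{-2\beta}\big(|\nabla u-X^\rho|^2+\rho^2|\nabla X^\rho|^2\big)$$
satisfies $\|U\|_{1,2B}\le C$. Hence there is a compact set $E_0\subset B$, with $\mu(E_0)\ge\delta\mu(B)/2$, on which
$$\det G_u\ge\delta\qquad\text{and}\qquad{\cal M}U\le C.$$
On $E_0$ we have $|\nabla u|\le C$ by continuity, so the eigenvalues of $G_u$ lie in $[c,C]$ there. Moreover,
\begin{equation}\label{lip}
|u(y)-u(x)|\le Cd(x,y),\qquad x\in E_0,\ y\in2B.
\end{equation}
Indeed, \eqref{mean} and $(P)$ give $\osc_{B(x,r)}u\le Cr$ for $r\le1/2$, and (F1) deals with larger distances.

The next lemma is the key step.

\begin{lem}\label{key}
There are $\eta,\kappa,\delta'\in(0,\frac1{100})$, depending only on $n,K,s,\delta$, with the following property. If $x,y\in E_0$ satisfy
$$0<d(x,y)\le\eta,\qquad|u(x)-u(y)|\le\kappa\,d(x,y),$$
then $B(x,2d(x,y))$ carries a $(k+1,\delta')$-frame.
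\end{lem}

\pf Set $v=G_u(x)^{-1/2}(u-u(x))$. Apply the same linear map to the tuples $X^\rho$, without renaming them. For dyadic $\rho$ and all $r\le1$,
\begin{equation}\label{good}
\|\nabla v-X^\rho\|_{2,B(x,r)}+\rho\|\nabla X^\rho\|_{2,B(x,r)}\le C\rho^\beta,\qquad\|\nabla v\|_{2,B(x,r)}\le C.
\end{equation}

\noindent{\em Step 1: the gradients are almost orthonormal.} Let $a\in\R^k$ be a unit vector. Apply $(P)$ to $|a\cdot X^\rho|$ on $B(x,\rho)$. Together with \eqref{good}, this gives constants $c_\rho$ such that
$$\big\||\nabla(a\cdot v)|-c_\rho\big\|_{2,B(x,\rho)}\le C\rho^\beta.$$
By doubling, $|c_\rho-c_{\rho/2}|\le C\rho^\beta$. By continuity, $c_\rho\to|\nabla(a\cdot v)(x)|=1$ as $\rho\to0$. Thus $|c_\rho-1|\le C\rho^\beta$, and polarization yields
\begin{equation}\label{gram}
\|G_v-I\|_{1,B(x,r)}\le Cr^\beta,\qquad r\le1.
\end{equation}

\noindent{\em Step 2: the heat kernel is Gaussian along the frame.} Let $\rho$ be dyadic, $t=\rho^2$, and $f_\tau=p_\tau(x,\cdot)$. We claim that, for $1\le i\le k$,
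\begin{equation}\label{gaussian}
\int_{B(x,1/2)}\big|2t\langle\nabla v_i,\nabla f_t\rangle+v_if_t\big|\,d\mu\le C\rho^{1+\beta}.
\end{equation}
Take $\chi\in C_c^\infty(B(x,1))$, equal to $1$ on $B(x,1/2)$, with $|\chi|+|\nabla\chi|\le C$. Put
$$w=\chi v_i,\qquad Y=\chi X_i^\rho,\qquad Z=\nabla w-Y,\qquad H=|Z|+\rho|\nabla Y|.$$
By \eqref{good}, $\|H\|_{2,B(x,r)}$ is at most $C\rho^\beta$ for $r\le1/2$, and at most $C$ for all $r$. So $H$ satisfies the hypothesis of Lemma \ref{average} with $a=C\rho^\beta$, for every $\tau\le t$.

Let $\psi\in C_c^\infty(M)$ with $|\psi|\le1$. Set $g_\tau=e^{-(t-\tau)\Delta}\psi$ and
$$J(\tau)=\int_M(2\tau\,Yf_\tau+wf_\tau)\,g_\tau\,d\mu,\qquad0<\tau\le t.$$
We have $J(0+)=0$, because $w(x)=0$ and $\int(Yf_\tau)g_\tau=-\int f_\tau\dv(g_\tau Y)$ stays bounded. Omitting the index $\tau$,
$$J'=2\int(Yf)g+2\tau\,{\cal B}_Y(f,g)+\int\langle\nabla w,f\nabla g-g\nabla f\rangle.$$
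Now $\nabla w=Y+Z$, and $\int(fYg-gYf)=-2\int(Yf)g-\int fg\dv Y$. The first term of $J'$ cancels, and
$$J'=2\tau\,{\cal B}_Y(f,g)-\int fg\dv Y+\int\langle Z,f\nabla g-g\nabla f\rangle.$$
Since $|g_\tau|\le1$, Lemma \ref{comm} gives
$$|J'(\tau)|\le C\int H\,\Phi_\tau W,\qquad W=\tau^{-1/2}+|\nabla g_\tau|.$$
Let $m=\min(\tau,t-\tau)$. By \eqref{gauss}, $|\Delta g_\tau|\le C/m$. Hence \eqref{l4} gives $\|W\|_{4,B'}\le Cm^{-1/2}$ on every ball $B'$ of radius $\sqrt m$. Lemma \ref{average} shows that $|J'(\tau)|\le C\rho^\beta m^{-1/2}$. We integrate over $(0,t)$ and take the supremum over $\psi$, to get
$$\|2t\,Yf_t+wf_t\|_1\le C\rho^{1+\beta}.$$
Finally $\|2t\,Zf_t\|_1\le2\rho\int H\Phi_t\le C\rho^{1+\beta}$, and \eqref{gaussian} follows.

\medskip
\noindent{\em Step 3: the new coordinate.} By \eqref{gauss} there is $A\ge1$ such that $p_t(x,z)\le p_t(x,x)/4$ whenever $t\le1$ and $d(x,z)\ge A\sqrt t$. Choose the dyadic number $\rho$ with $A\rho\le d(x,y)<2A\rho$. We fix $\kappa$ so small that the hypothesis forces $|v(y)|\le\rho$. Put
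$$t=\rho^2,\qquad B'=B(x,2d(x,y)),\qquad f=V(x,\rho)f_t,\qquad q=f\,e^{|v|^2/4t}.$$
Then $q(x)\ge c$ and $q(y)\le q(x)/2$. We use \eqref{holder}, and \eqref{lip} at both $x$ and $y$. They show that the values of $q$ on $B(x,c\rho)$ exceed its values on $B(y,c\rho)$ by a fixed amount, for a small enough $c$. By $(P)$ and $(D)$,
$$\|\rho\nabla q\|_{2,B'}\ge c.$$
On $4B'$ we have $|v|\le C\rho$, $|\Delta v|\le C$ and $|f|+t|\Delta f|\le C$. Since
\begin{equation}\label{gradq}
\nabla q=e^{|v|^2/4t}\Big(\nabla f+\frac f{2t}\sum_jv_j\nabla v_j\Big),
\end{equation}
\eqref{l4} gives $\|\rho\nabla q\|_{4,B'}\le C$. These two bounds imply that $|\rho\nabla q|\ge c_0$ on a subset of $B'$ of measure at least $c_0\mu(B')$, where $c_0>0$ does not depend on $\rho$.

On the other hand,
$$\rho\langle\nabla q,\nabla v_i\rangle=\frac{e^{|v|^2/4t}}{2\rho}\Big(2t\langle\nabla v_i,\nabla f\rangle+v_if+f\sum_j(G_v-I)_{ij}v_j\Big).$$
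By \eqref{gram} and \eqref{gaussian}, $\|\rho\langle\nabla q,\nabla v_i\rangle\|_{1,B'}\le C\rho^\beta\le C\eta^\beta$. Choose $\eta$ small. By Chebyshev's inequality, there is a subset of $B'$ of measure at least $c_0\mu(B')/2$ on which $G_v\ge I/2$ and $\rho\nabla q$ is at distance at least $c_0/2$ from the span of $\nabla v_1,\dots,\nabla v_k$. By \eqref{gradq}, $\rho\nabla f$ is then at distance at least $c$ from this span. So the map
$$u'=(v_1,\dots,v_k,\rho f)$$
has $\det G_{u'}\ge c$ on that subset, which is (F3) on $B'$. Condition (F1) was checked above. Condition (F2) follows from \eqref{good} for $v$, and from $(H_s)$ for $\rho f$, with the exponent $\min(\beta,s)$. \eop

We also need to know that $u$ does not concentrate the measure.

\begin{lem}\label{krylov}
If $k\ge1$, then $\mu(E_0\cap u^{-1}(S))\le C|S|^{1/k}\mu(B)$ for every Borel set $S\subset\R^k$, where $|S|$ is its Lebesgue measure.
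\end{lem}

\pf Let $\Omega\subset\R^k$ be the ball of radius $2/\delta$ about $0$, and let $\phi$ be smooth and positive on $\overline\Omega$. By \cite{CNS}, there is a smooth convex function $\Psi$ on $\overline\Omega$, vanishing on the boundary, with $\det D^2\Psi=\phi^k$. Alexandrov's estimate gives $|\Psi|\le C\|\phi\|_{L^k(\Omega)}$. By convexity, $D\Psi$ has the same bound on $\frac12\overline\Omega$, which contains $u(2B)$. By the arithmetic-geometric mean inequality, on $2B$,
$$k\,\phi(u)(\det G_u)^{1/k}\le{\rm tr}\big(D^2\Psi(u)\,G_u\big)=D\Psi(u)\cdot\Delta u-\Delta(\Psi\circ u).$$
Integrate against a non-negative Lipschitz cut-off, equal to $1$ on $B$ and supported in $2B$. This gives
$$\int_{E_0}\phi(u)\,d\mu\le C\|\phi\|_{L^k(\Omega)}\int_{2B}(|\Delta u|+|\nabla u|)\,d\mu\le C\|\phi\|_{L^k(\Omega)}\,\mu(B).$$
The claim follows for compact $S$ by approximating $\one_S$ from above, and then for Borel $S$ by inner regularity. \eop

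\subsection{The stopping time argument}

\begin{pro}\label{piece}
Let $0\le k\le n$ and $0<\delta\le1$. There is $\Lambda=\Lambda(n,K,s,\delta)$ with the following property. If a ball $B$ of radius $r\le1$ carries a $(k,\delta)$-frame, then there are a Borel set $E\subset2B$ with $\mu(E)\ge\mu(B)/\Lambda$, a $\Lambda$-bi-Lipschitz embedding $F:E\to\R^n$ and, for each $x\in E$, lengths $r\ge\ell_1(x)\ge\dots\ge\ell_n(x)>0$, such that $\ell_i(x)=r$ for $i\le k$ and
\begin{equation}\label{lengths}
|F_i(x)|\le\ell_i(x)\quad(1\le i\le n),\qquad\Lambda^{-1}\le\frac{V(x,\rho)}{v_{\ell(x)}(\rho)}\le\Lambda\quad(0<\rho\le r).
\end{equation}
\end{pro}

\pf We argue by descending induction on $k$, for all $\delta$ at once. By scaling, $r=1$. We keep the notation of the previous subsection. Choose a compact set $E_1\subset E_0$ of diameter at most $\eta$ with $\mu(E_1)\ge c\mu(B)$. For $x\in E_1$, define
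$$\sigma(x)=\max\{d(x,y):\ y\in E_1,\ |u(x)-u(y)|\le\kappa\,d(x,y)\}.$$
If $\sigma(x)>0$, then $B(x,2\sigma(x))$ carries a $(k+1,\delta')$-frame, by Lemma \ref{key}.

We first find $E_2\subset E_1$, with $\mu(E_2)\ge\mu(E_1)/2$, such that
\begin{equation}\label{power}
V(x,\rho)\simeq\rho^k\mu(B),\qquad x\in E_2,\quad\sigma(x)<\rho\le1.
\end{equation}
Write $B^k$ for balls of $\R^k$. For $x\in E_1$ and $\sigma(x)<\rho\le1$, the definition of $\sigma$ and \eqref{lip} give
\begin{equation}\label{incl}
E_1\cap u^{-1}B^k(u(x),\kappa\rho)\ \subset\ E_1\cap B(x,\rho)\ \subset\ u^{-1}B^k(u(x),C_1\rho).
\end{equation}
If $k=0$, this says that $E_1\subset B(x,\rho)$, and $E_2=E_1$ will do. If $k\ge1$, let $\nu(S)=\mu(E_1\cap u^{-1}S)/\mu(B)$. Remove from $E_1$ the points $x$ for which, for some $\rho\le1$, one of the following holds:
\begin{gather*}
\mu(E_1\cap B(x,\rho))<V(x,\rho)/\lambda,\qquad\nu(B^k(u(x),\kappa\rho))<\rho^k/\lambda,\\
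\nu(B^k(u(x),C_1\rho))>\lambda\rho^k.
\end{gather*}
The first two conditions remove a set of measure at most $C\mu(B)/\lambda$. This follows from Vitali's covering lemma, applied to the balls five times smaller, in $2B$ and in a bounded part of $\R^k$ respectively. By the Hardy--Littlewood inequality, the third condition confines $u(x)$ to a set of Lebesgue measure at most $C/\lambda$. By Lemma \ref{krylov}, it removes a set of measure at most $C\lambda^{-1/k}\mu(B)$. For a large constant $\lambda$, the remaining set $E_2$ has at least half the measure of $E_1$, and \eqref{incl} implies \eqref{power}.

Suppose that $k=n$. Then $\sigma=0$ on $E_1$, so $u$ is bi-Lipschitz there. As $\rho\to0$, the ratio $V(x,\rho)/\rho^n$ tends to the volume of the Euclidean unit ball. So \eqref{power} gives $\mu(B)\simeq1$. We take $E=E_2$, $F=\delta u$ and $\ell_i=1$.

Suppose that $k<n$. The same asymptotics and \eqref{power} show that $\sigma>0$ on $E_2$. By Vitali's lemma, there are balls $B_m=B(x_m,r_m)$, with $x_m\in E_2$ and $r_m=2\sigma(x_m)$, such that the balls $10B_m$ are disjoint and the balls $50B_m$ cover $E_2$. The induction hypothesis, applied in $B_m$ with $(k+1,\delta')$, provides $E^m$, $F^m$ and $\ell^m$. The set $E=\bigcup_mE^m$ lies in $2B$ and has measure at least $c\mu(B)$. For $x\in E^m$, define
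$$F(x)=\frac\delta2\Big((u(x_m),0)+\frac\kappa{\sqrt n}F^m(x)\Big),\qquad\ell_i(x)=\begin{cases}1&\text{if }i\le k,\\ \ell_i^m(x)&\text{if }i>k.\end{cases}$$
Clearly $|F_i|\le\ell_i$, and $F$ is uniformly bi-Lipschitz on each $E^m$. Let $x\in E^m$ and $y\in E^l$ with $m\ne l$. Then $d(x_m,x_l)\ge10(r_m+r_l)$. Consequently
$$d(x,y)\simeq d(x_m,x_l),\qquad\kappa\,d(x_m,x_l)\le|u(x_m)-u(x_l)|\le Cd(x_m,x_l),$$
whereas
$$\frac\kappa{\sqrt n}\big(|F^m(x)|+|F^l(y)|\big)\le\kappa(r_m+r_l)\le\frac\kappa{10}\,d(x_m,x_l).$$
So $F$ is bi-Lipschitz on $E$.

It remains to check the volume estimate at $x\in E^m$. For $\rho\le r_m$ we have $v_{\ell(x)}(\rho)=v_{\ell^m(x)}(\rho)$, and the induction hypothesis applies. For $r_m\le\rho\le1$, doubling and \eqref{power} give
$$V(x,\rho)\simeq V(x_m,\rho)\simeq(\rho/r_m)^kV(x,r_m)\simeq(\rho/r_m)^kv_{\ell(x)}(r_m)=v_{\ell(x)}(\rho).$$
This completes the induction. \eop

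We apply the proposition with $k=0$ to the ball $\frac12B$, and use doubling. This gives:
\begin{quote}
$(*)$\quad Every ball $B$ of radius $r\le1$ contains a Borel set $E$ with $\mu(E)\ge\mu(B)/\Lambda$, carrying a $\Lambda$-bi-Lipschitz map $F$ and lengths $\ell_i(x)\le r$ that satisfy \eqref{lengths}. Here $\Lambda=\Lambda(n,K,s)$.
\end{quote}

\subsection{From a fixed fraction to most of the ball}

The following lemma is stated so as to serve for Theorem \ref{box} too. Fix a symmetric convex set $\Pi\subset\R^n$. Call a Borel subset of $M$ {\em $L$-flat} if it has an $L$-bi-Lipschitz embedding in $\Pi$. If $M$ is compact, radii larger than its diameter can be reduced to the diameter before scaling. So we may assume that ${\rm diam}\,M\ge1$.

\begin{lem}\label{most}
Let $B$ be a ball of radius $1$ and let $\Gamma\subset B$ be a Borel set. Suppose that every ball $B'\subset B$ of radius at most $1$ contains a Borel set $E$ such that $\mu(E)\ge\mu(B')/\Lambda$ and $E\cap\Gamma$ is $L_0$-flat. Then, for every $\ep>0$, $B$ contains an $L$-flat set $E'$ with
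$$\mu(B\setminus E')\le\ep\mu(B)+C_\ep\,\mu(B\setminus\Gamma).$$
Here $C_\ep$ depends only on $n,K,\Lambda,\ep$, while $L$ depends also on $L_0$.
\end{lem}

\pf With the induced distance and measure, $B$ is a doubling space, and each of its balls contains a ball of $M$ of comparable radius (see the proof of \cite[Lemma 4.1]{ACDH}). Take Christ's dyadic cubes \cite{Ch} on $B$, with $B$ as top cube. A cube $Q$ of size $r_Q\le1$ has diameter at most $Cr_Q$ and contains a ball of $M$ of radius $cr_Q$. Its parent $\hat Q$ has comparable size. For some $a>0$ and all $\tau\le1$,
$$\mu\{x\in Q:\ d(x,B\setminus Q)\le\tau r_Q\}\le C\tau^a\mu(Q).$$
Since $M$ is connected and doubling, we may also assume that $V(x,\tau r)\le C\tau^aV(x,r)$ for $r\le1$.

Say that $(\theta,A)$ is {\em attained} if there is $L$ such that every cube $Q$ contains an $L$-flat set $E'$ with
$$\mu(Q\setminus E')\le\theta\mu(Q)+A\mu(Q\setminus\Gamma).$$
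The pair $(1,0)$ is attained. By hypothesis, there is $c_0>0$ such that each cube $Q$ contains a set $E$ with $\mu(E)\ge2c_0\mu(Q)$ and $E\cap\Gamma$ $L_0$-flat. We show that if $(\theta,A)$ is attained, so is $((1-c_0/2)\theta,\,A+1+1/c_0)$. Finitely many iterations then prove the lemma.

Fix $Q$ and such a set $E$. Let $Q_m$ be the maximal subcubes of $Q$ with $\mu(E\cap Q_m)<c_0\mu(Q_m)$, listed by non-increasing size $r_m$. Then $\sum\mu(Q_m)\le(1-c_0)\mu(Q)$, and almost every point of $Q\setminus\bigcup Q_m$ belongs to $E$.

Let $\tau>0$ be small. Successively choose a point $x_m\in E\cap\Gamma\cap\hat Q_m$ outside the balls $B(x_l,\tau r_l)$ about the points already chosen. If there is none, discard $Q_m$. The set $O=\bigcup B(x_m,\tau r_m)$ has measure at most $C\tau^a\mu(Q)$. If $Q_m$ is discarded, then $O\cup(Q\setminus\Gamma)$ contains $E\cap\hat Q_m$, which fills at least a fraction $c_0$ of $\hat Q_m$. So the discarded cubes have total measure at most $(\mu(O)+\mu(Q\setminus\Gamma))/c_0$.

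In each retained cube $Q_m$, take the flat set provided by $(\theta,A)$, and remove its points within distance $\tau r_m$ of $B\setminus Q_m$. Call the result $E_m$. Put
$$E_*=(E\cap\Gamma)\setminus\Big(O\cup\bigcup Q_m\Big),\qquad E'=E_*\cup\bigcup E_m.$$
Then
$$\mu(Q\setminus E')\le\big((1-c_0)\theta+C\tau^a\big)\mu(Q)+(A+1+1/c_0)\,\mu(Q\setminus\Gamma),$$
and we fix $\tau$ so that $C\tau^a\le c_0\theta/2$.

Let us check that $E'$ is flat. Let $F$ be the embedding of $E\cap\Gamma$. Let $F_m$ be the embedding of $E_m$, translated so as to vanish at some point. It takes values in $2\Pi$, and $|F_m|\le CLr_m$. Define $F'=F$ on $E_*$, and $F'=F(x_m)+\lambda F_m$ on $E_m$.

Write $(\hat x,r(x))=(x,0)$ for $x\in E_*$, and $(\hat x,r(x))=(x_m,r_m)$ for $x\in E_m$. Suppose that $x,y\in E'$ do not lie in the same $E_m$, and let $r=\max(r(x),r(y))$. By construction,
$$d(x,y)\ge\tau r,\qquad d(\hat x,\hat y)\ge\tau r,\qquad|d(x,y)-d(\hat x,\hat y)|\le Cr.$$
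Hence $d(x,y)$ and $d(\hat x,\hat y)$ are comparable. Also $F'(x)-F'(y)$ differs from $F(\hat x)-F(\hat y)$ by at most $C\lambda Lr$. For a small $\lambda\le1$, depending on $L,L_0,\tau$, the map $F'/3$ is therefore a bi-Lipschitz embedding of $E'$ in $\Pi$, with a constant independent of $Q$. \eop

Theorem \ref{main} follows from $(*)$ and Lemma \ref{most}, with $\Gamma=B$ and $\Pi=\R^n$.

\section{The second order Riesz transform}

In this section $(R^2)$ holds up to scale $1$. For a smooth vector field $b$, set
$${\cal N}b=\big({\cal M}(|b|^2+|\nabla b|^2)\big)^{1/2}.$$
This is a continuous function, since the mean of a continuous function over $B(x,r)$ extends continuously to $(x,r)\in M\times[0,1]$.

\subsection{The heat kernel on the diagonal}

\begin{lem}\label{diag}
For $t\le1$ and every smooth vector field $b$, the derivative of the function $x\mapsto\log p_t(x,x)$ along $b$ is bounded in absolute value by $C{\cal N}b$.
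\end{lem}

\pf Fix $x$. Let $f_\tau=p_\tau(x,\cdot)$ and $Y=\chi b$, with $\chi$ as in the proof of Lemma \ref{key}. Then $\|\nabla Y\|_{2,B(x,r)}\le C{\cal N}b(x)$ for all $r>0$. Consider
$$J(\tau)=\int_M(Yf_{t-\tau})\,f_\tau\,d\mu,\qquad0<\tau\le t/2.$$
By symmetry of the heat kernel, $J(0+)=Yf_t(x)$ is half the derivative of $p_t(x,x)$ along $b$. By Lemma \ref{average},
$$|J(t/2)|=\frac12\Big|\int_Mf_{t/2}^2\dv Y\,d\mu\Big|\le\frac{C{\cal N}b(x)}{V(x,\sqrt t)}.$$
Next, $J'(\tau)=-{\cal B}_Y(f_{t-\tau},f_\tau)$. By Lemma \ref{comm},
$$|J'(\tau)|\le C\int|\nabla Y|\,\Phi_\tau W,\qquad W=\tau^{-1/2}|\nabla f_{t-\tau}|+|\Delta f_{t-\tau}|.$$
On every ball $B'$ of radius $\sqrt\tau$, \eqref{l4}, \eqref{gauss} and \eqref{holder} give
$$\|W\|_{4,B'}\le\frac{C(\tau/t)^{\alpha/2}}{\tau\,V(x,\sqrt t)}.$$
This is integrable in $\tau$. Lemma \ref{average} then yields $|J(0+)|\le C{\cal N}b(x)/V(x,\sqrt t)$. We conclude by the lower bound in \eqref{gauss}. \eop

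\begin{lem}\label{necas}
Let $\phi$ be locally Lipschitz, with $|b\phi|\le{\cal N}b$ almost everywhere for every smooth vector field $b$. If $B$ is a ball of radius $1$ and $m$ is a median of $\phi$ on $B$, then $\|\phi-m\|_{1,B}\le C$.
\end{lem}

\pf By truncation we may assume that $\phi$ is bounded. Let $z$ be the centre of $B$, and let $\omega=e^{-Ad(z,\cdot)}$, with a constant $A$ so large that $\int\omega\,d\mu\le C\mu(B)$. By \eqref{gauss}, $e^{-t\Delta}\omega\le C\omega$ for $t\le1$. By iteration, $(\lambda+\Delta)^{-1}\omega\le C\omega$ for a large constant $\lambda$.

Take $g_1,g_2\in C_c^\infty(B)$ with values in $[0,1]$, and set
$$\eta_i=(\lambda+\Delta)^{-1}g_i,\qquad b=\eta_1\nabla\eta_2-\eta_2\nabla\eta_1.$$
Then $\dv b=\eta_2g_1-\eta_1g_2$ and $\eta_i+|\Delta\eta_i|\le C\omega$. Lemma \ref{interior} bounds $\nabla\eta_i$ in $L^4$ and $\nabla^2\eta_i$ in $L^2$ on balls of radius $1$. Hence, for all $y\in M$,
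$$\big\||b|+|\nabla b|\big\|_{2,B(y,2)}\le C\omega(y)^2.$$
By Kolmogorov's inequality, $\|{\cal N}b\|_{1,B(y,1)}\le C\omega(y)^2$. Therefore $\int{\cal N}b\,d\mu\le C\mu(B)$. The field $\phi b$ and its divergence are integrable, so we may integrate by parts. With $k_\lambda$ the kernel of $(\lambda+\Delta)^{-1}$,
$$\iint(\phi(x)-\phi(y))\,k_\lambda(x,y)\,g_1(x)g_2(y)\,d\mu(x)d\mu(y)=\int\phi\dv b\,d\mu\le C\mu(B).$$
By dominated convergence, the double integral has the same bound when $g_1=\one_{B\cap\{\phi\ge m\}}$ and $g_2=\one_{B\cap\{\phi\le m\}}$. Each of these two sets has measure at least $\mu(B)/2$. On their product, $\phi(x)-\phi(y)=|\phi(x)-m|+|\phi(y)-m|$. Finally, \eqref{gauss} gives $k_\lambda\ge c/\mu(B)$ on $B\times B$, and the lemma follows. \eop

Let ${\cal L}$ be the set of functions $h$ on $(0,1]$ such that $h(\rho)-n\log\rho$ is bounded, with the uniform distance. For $x\in M$, put
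$$h_x(\rho)=-\log p_{\rho^2}(x,x).$$
By \eqref{gauss}, $|h_x(\rho)-\log V(x,\rho)|\le C$. In particular $h_x\in{\cal L}$.

\begin{pro}\label{bmo}
Let $\Theta:{\cal L}\to\R$ be $1$-Lipschitz and let $\phi(x)=\Theta(h_x)$. If $B$ is a ball of radius $1$ and $m$ is a median of $\phi$ on $B$, then $\int_Be^{c|\phi-m|}\,d\mu\le C\mu(B)$.
\end{pro}

\pf Along an integral curve $\xi$ of a smooth field $b$, Lemma \ref{diag} gives
$$\|h_{\xi(\tau)}-h_{\xi(0)}\|_\infty\le C\int_0^\tau{\cal N}b(\xi(\tau'))\,d\tau'.$$
Using coordinate fields, we see that $\phi$ is locally Lipschitz. Also $|b\phi|\le C{\cal N}b$ wherever $\phi$ is differentiable. By Lemma \ref{necas}, the mean oscillation of $\phi$ on balls of radius $1$ is at most $C$.

Now let $B'=B(y,r)$ with $r<1$. Let $h'_x$ be equal to $h_x$ on $(0,r]$ and to $h_y$ on $(r,1]$. By doubling, $\|h'_x-h_x\|_\infty\le C$ for $x\in B'$. The quantity $\Theta(h'_x)$ is a $1$-Lipschitz function of the restriction of $h_x$ to $(0,r]$. After scaling, the first part of the proof bounds its mean oscillation on $B'$.

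Thus $\phi$ has uniformly bounded mean oscillation on all balls of radius at most $1$. The John--Nirenberg inequality concludes the proof. \eop

\subsection{Proof of Theorem \ref{box}}

Let $B$ have radius $1$. Consider the following $1$-Lipschitz functions on ${\cal L}$:
$$\Theta_k(h)=\sup_{0<\rho\le1}(h(\rho)-k\log\rho)\quad(0\le k\le n),\qquad\Theta_{n+1}(h)=\inf_{\ell}\|h-\log v_\ell\|_\infty,$$
where the infimum is over $1\ge\ell_1\ge\dots\ge\ell_n>0$. For such $\ell$ and for $k\le n$,
\begin{equation}\label{legendre}
\Theta_k(\log v_\ell)=\log\prod_{i>k}\ell_i,\qquad v_\ell(\rho)=\min_{0\le k\le n}\rho^k\prod_{i>k}\ell_i.
\end{equation}
Hence $\|\log v_\ell-\log v_{\ell'}\|_\infty\le\max_{k\le n}|\Theta_k(\log v_\ell)-\Theta_k(\log v_{\ell'})|$. It follows that, for all $h\in{\cal L}$ and all $\ell$,
\begin{equation}\label{dist}
\|h-\log v_\ell\|_\infty\le2\,\Theta_{n+1}(h)+\max_{k\le n}|\Theta_k(h)-\Theta_k(\log v_\ell)|.
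\end{equation}

Let $\phi_k(x)=\Theta_k(h_x)$, and let $m_k$ be a median of $\phi_k$ on $B$. By Proposition \ref{bmo}, the set $E$ of $(*)$ contains a point $x_*$ with $|\phi_k(x_*)-m_k|\le C$ for all $k\le n+1$. Set $\ell=\ell(x_*)$. Since $\|h_{x_*}-\log v_\ell\|_\infty\le C$, we have $|m_{n+1}|\le C$, and $|m_k-\Theta_k(\log v_\ell)|\le C$ for $k\le n$. By \eqref{dist},
$$\sup_{0<\rho\le1}\Big|\log\frac{V(x,\rho)}{v_\ell(\rho)}\Big|\le C+2\sum_{k=0}^{n+1}|\phi_k(x)-m_k|.$$
Proposition \ref{bmo} and H\"older's inequality now give \eqref{profile}.

For the embedding, let $\Gamma$ be the set of points of $B$ where this supremum is at most $T$. Then $\mu(B\setminus\Gamma)\le Ce^{-\gamma T}\mu(B)$. Let $B'\subset B$ be a ball of radius $r'\le1$, and take $E$, $F$ and $\ell(\cdot)$ from $(*)$, applied to $B'$. For $x\in E\cap\Gamma$, the functions $v_{\ell(x)}$ and $v_\ell$ are comparable on $(0,r']$, with a constant depending on $T$. By \eqref{legendre} at scale $r'$, $\ell_i(x)$ is comparable to $\min(\ell_i,r')$. In particular $|F_i(x)|\le C_T\ell_i$, so $F/C_T$ embeds $E\cap\Gamma$ in $\Pi_\ell$.

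Lemma \ref{most} thus applies with $\Pi=\Pi_\ell$. Its constant $C_\ep$ does not depend on $T$. We choose $T$ so that $C_\ep\,\mu(B\setminus\Gamma)\le\ep\mu(B)$, and obtain the required set, with $2\ep$ in place of $\ep$. The last assertion of the theorem is proved in the next section. \eop

\section{Limit spaces and volume growth}

\noindent{\bf Proof of Theorem \ref{limit}:} We may assume that ${\cal X}$ is not a point. Realize the convergence in a common proper metric space, so that the normalized measures $\m_j$ converge weakly to $\m$. The space ${\cal X}$ is geodesic, and $\m$ is locally doubling with full support. Let $S_k$ be the Borel set of points $x\in{\cal X}$ such that
$$0<\liminf_{\rho\to0}\rho^{-k}\m(B(x,\rho))\le\limsup_{\rho\to0}\rho^{-k}\m(B(x,\rho))<\infty.$$
By the density theorems \cite[2.10.19]{Fe}, $\m$ and ${\cal H}^k$ have the same null sets on $S_k$.

We use the following observation twice. Suppose that $x_j\to x$, that $\ell^j\to\ell\in[0,r]^n$, and that $V(x_j,\rho)\simeq v_{\ell^j}(\rho)$ for $\rho\le r$, uniformly in $j$. Then $x\in S_k$, where $k$ is the number of non-zero $\ell_i$. Indeed, by weak convergence and doubling,
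$$\frac{\m(B(x,\rho))}{\m(B(x,r))}\simeq\lim_j\frac{v_{\ell^j}(\rho)}{v_{\ell^j}(r)}=\prod_{i\le k}\min(\rho/\ell_i,1).$$

Let $B\subset{\cal X}$ be a ball of small radius $r$, and let $B_j\subset M_j$ be balls of radius $r$ whose centres converge to that of $B$. Apply $(*)$ to $B_j$. Along a subsequence, the closures of the sets $\{(x,F_j(x),\ell^j(x)):x\in E_j\}$ converge in the Hausdorff sense to a compact subset of ${\cal X}\times\R^n\times[0,r]^n$. Its projection $E\subset\overline B$ satisfies $\m(E)\ge\m(B)/\Lambda$. The second coordinate is a $\Lambda$-bi-Lipschitz function $F$ of the first. By the observation and \eqref{lengths},
$$E\subset S_0\cup\dots\cup S_n,\qquad F(E\cap S_k)\subset\R^k\times\{0\}.$$
Let $S$ be the union of these sets $E$, as $B$ runs over the balls with small rational radii and centres in a countable dense set. Then $S$ has positive lower density at every point. By Lebesgue's density theorem, it has full measure. The sets ${\cal X}_k=S\cap S_k$ have the stated properties.

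Assume now $(R^2)$. Let $\ell^j$ be the lengths given by \eqref{profile} for $B_j$. Pass to a subsequence along which $\ell^j\to\ell$, and let $k$ be the number of non-zero $\ell_i$. Let $\Gamma_j\subset B_j$ be the set where the supremum in \eqref{profile} is at most $T$. A Hausdorff limit $\Gamma$ of the closures of these sets lies in $S_k$, by the observation. It satisfies $\m(B\setminus\Gamma)\le Ce^{-\gamma T}\m(B)$. Letting $T\to\infty$, we see that almost all of $B$ lies in $S_k$. Two intersecting balls have the same $k$. Since ${\cal X}$ is connected, $k$ is constant. \eop

\noindent{\bf Proof of Corollary \ref{vol}:} The argument is the same under the assumptions of Theorem \ref{main} and under those of Theorem \ref{box}. In both cases $(*)$ holds for all radii, by scaling.

1. By $(*)$, $B(x,r)$ contains a point $x'$ with $V(x',r)\le\Lambda r^n$. Doubling gives $V(x,r)\le Cr^n$.

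2. For each $r>1$, $(*)$ provides $\ell$ with $v_\ell(\rho)\simeq\rho^\nu$ on $[1,r]$, with constants independent of $r$. There is a subinterval, whose endpoints have ratio at least $r^{1/(n+1)}$, on which $v_\ell$ is a monomial of degree in $\{0,\dots,n\}$. Letting $r\to\infty$ shows that $\nu$ is one of these integers.

3. By $(D)$, the group has polynomial growth, so it is virtually nilpotent \cite{Gr}. Its asymptotic cone is a Carnot group $N$, which is abelian only if the group is virtually abelian \cite{Pa1}. A tangent cone at infinity of $M$ is bi-Lipschitz to $N$. By Theorem \ref{limit}, some subset of $N$, of positive measure for a doubling measure, has a bi-Lipschitz embedding in $\R^n$. The dilates of this subset about a density point become dense. Hence, by Ascoli's theorem, $N$ itself has such an embedding. Pansu's differentiation theorem \cite{Pa2} then provides an injective homomorphism from $N$ to $\R^n$, so $N$ is abelian. \eop

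\section{Concluding remarks}

It matters that derivatives of vector fields are taken with the Levi-Civita connection. On a nilpotent Lie group the operators $X_iX_j\Delta^{-1}$ are bounded on $L^2$ \cite{ERS}, but they correspond to a connection with torsion. The absence of torsion enters our proof in Lemma \ref{comm}, through the symmetry of the Hessian.

Condition $(G_4)$ is used only for \eqref{l4}, which allows us to integrate a product of two gradients against $|\nabla Y|\in L^2$. We do not know whether it can be removed from Theorem \ref{main} when $s<1$. We have also not determined the smallest order of Riesz transform that forces the dimension of limit spaces to be constant.

\end{document}
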